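\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper,total={6in,9in}]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\dd}{\mathrm d}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\op}[1]{[\![#1]\!]}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
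\newtheorem{example}[theorem]{Example}
\newtheorem{assumption}{Assumption}
\renewcommand{\theassumption}{\Alph{assumption}}
\numberwithin{equation}{section}

\title{Energy solutions of subcritical singular SPDEs\\ are strong solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Energy solutions of singular SPDEs that preserve white noise are known to be unique in law under general conditions. We prove that throughout the subcritical regime they are pathwise unique functions of the initial condition and the noise, and that they are Lipschitz continuous in probability with respect to the nonlinearity. The result holds on any Gelfand triple for which the linear operator is strictly positive and its eigenvalues grow at least polynomially. The coupling may be arbitrarily large, the nonlinearity may have any degree, and in the quadratic case a gain of more than half a logarithm over critical scaling suffices. No linearizing transformation or tree expansion is used. Applications include Burgers systems with measurable coefficients, the regional fractional Burgers equation of any order $\gamma>3/2$, and hyperviscous Navier--Stokes equations in arbitrary bounded open sets. An example shows that at criticality pathwise uniqueness can fail while uniqueness in law holds.

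\vspace{10pt}
\noindent\textbf{MSC2020 subject classification:} 60H17, 60H07, 60H50\\
\textbf{Keywords:} Energy solutions, pathwise uniqueness, strong solutions, Gelfand triple
\end{abstract}

\section{Introduction}

A stochastic equation can be well posed in two senses. It may determine the law of its solution, or it may determine the solution itself from the initial condition and the noise. Only the second property allows us to compare different equations, or an equation and its approximations, under the same realization of the noise. Tsirelson's example~\cite{Tsi} shows that it does not follow from the first, even if the noise is additive.

For singular SPDEs the two properties have come from different theories. Regularity structures~\cite{Hai,BCCH} and paracontrolled distributions~\cite{GIP} express the solution through finitely many polynomial functionals of the noise. They give strong solutions to large classes of subcritical equations on the torus, see for example~\cite{FH} for Burgers systems, and~\cite{Ji} and its references for fractional Burgers equations. The number of functionals diverges as the equation approaches criticality, and each has to be estimated by means of fine properties of the heat kernel. Already a flat boundary requires a substantial extension of the theory~\cite{GH}.

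Energy solutions, introduced in~\cite{GoJ,GuJ}, use the invariant measure instead. Their uniqueness in law was proved for the stochastic Burgers equation in~\cite{GP18}, and for other subcritical equations in~\cite{GP20,GT}. Gr\"afner, Perkowski and Popat~\cite{GPP} obtained it for
\begin{equation}\label{eq:spde}
 \partial_t u=-Au+{:}B(u,u){:}+\sqrt{2A}\,\xi
\end{equation}
on an abstract Gelfand triple, essentially from one scaling critical bound on $B$. Their result does not see the geometry of the domain or the regularity of the coefficients. It leaves open whether $u$ is a function of $(u_0,\xi)$. For Burgers equations, pathwise uniqueness of energy solutions has been proved when the Cole--Hopf transform applies~\cite{GP18,GPS}, and for $A=(-\Delta)^\theta$ with $\theta>5/4$~\cite{GuJ}, far from the critical value $3/4$. We know of no general result.

In this paper we show that subcritical energy solutions are strong, with the same indifference to geometry as in~\cite{GPP}. We never write an equation for the difference of two solutions $u$ and $v$, because it would contain products that we cannot define. We estimate the differences $F(u_t)-F(v_t)$ for all observables $F$ at once. A backward equation expresses such a difference as a stochastic integral of the differences of $DF$, plus a drift. Differentiation lowers the polynomial degree, so it is a strict contraction in a norm that weighs the degree exponentially. Iteration therefore removes the stochastic integrals. Subcriticality lets us arrange that the part of degree $m$ of the drift involves only frequencies up to $Ke^m$. The sum of all drifts is then Lipschitz in a weak norm, with a random constant, and a Gronwall argument concludes.

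Several ingredients are borrowed. The iteration of It\^o's formula along a backward equation goes back to Veretennikov and Krylov~\cite{VK}, see also~\cite{LR}. Removing a singular drift by a Kolmogorov equation is Zvonkin's idea~\cite{Zvo}, used in Hilbert spaces in~\cite{DFPR}. A frequency cutoff that depends on the degree appears in the controlled functions of~\cite{GP20}. Lipschitz bounds with an integrable constant are familiar from~\cite{CDL}. What is new is that these devices, combined with exponential weights, give a closed estimate.

\subsection*{Statement of the main results}

Let $H$ be a real separable Hilbert space, and fix $T>0$.

\begin{assumption}\label{ass:A}
The operator $A$ is self-adjoint on $H$. It has an orthonormal basis of eigenvectors $(e_k)$ with eigenvalues $0<\lambda_1\le\lambda_2\le\dots$, and $\sum_k\lambda_k^{1-\sigma}<\infty$ for some $\sigma>1$.
\end{assumption}

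The Gelfand triple is $V\subset H\subset V^*$ with $\|h\|_V=\|A^{1/2}h\|_H$. We write $\Pi_K$ for the projection onto the $e_k$ with $\lambda_k\le K$. The law of white noise is $\mu=N(0,1)^{\otimes\mathbb N}$ in the coordinates $x_k=\langle x,e_k\rangle$. It is carried by the Hilbert space $E$ with norm $\|x\|_E^2=\sum_k\lambda_k^{-\sigma}x_k^2$. The noise is $\xi=\partial_tW$, where $W=(W^k)$ is a sequence of independent Brownian motions.

The nonlinearity is a trilinear form $\langle B(f,g),h\rangle$ on the span of the $e_k$. We always require that it is symmetric in $f,g$ and that $\langle B(f,f),f\rangle=0$. For a finite symmetric tensor $\varphi=\sum\varphi_{ij}e_i\otimes e_j$ let $B(\varphi)=\sum\varphi_{ij}B(e_i,e_j)$ and $\|\varphi\|_{V\otimes H}^2=\sum\lambda_i\varphi_{ij}^2$. We set
\[
 \|B\|=\sup_{\varphi,h}\frac{|\langle B(\varphi),h\rangle|}{\|\varphi\|_{V\otimes H}\|h\|_V},\qquad
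 B^K=\Pi_KB(\Pi_K\cdot,\Pi_K\cdot),\qquad \omega(K)=\|B-B^K\|.
\]
The scaling critical bound of~\cite{GPP} is $\|B\|<\infty$, which makes $\omega$ bounded.

\begin{assumption}\label{ass:B}
We have $\|B\|<\infty$ and $\omega(K)\sqrt{\log K}\to0$ as $K\to\infty$.
\end{assumption}

In examples that are subcritical in the usual sense, $\omega(K)$ decays like a power of $K$. Energy solutions are defined in Definition~\ref{def:energy}.

\begin{theorem}[Strong existence and pathwise uniqueness, Theorems~\ref{thm:existence} and~\ref{thm:GPP} below]\label{thm:main}
Under Assumptions~\ref{ass:A} and~\ref{ass:B} there is a measurable, non-anticipating map $\Phi$ with the following properties.
\begin{enumerate}[i.]
\item If the law of $u_0$ has a bounded density with respect to $\mu$, then $\Phi(u_0,W)$ is an energy solution of~\eqref{eq:spde}, and it is the only one with initial condition $u_0$ and noise $W$.
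\item If the assumptions of~\cite{GPP} also hold, then every energy solution in the sense of~\cite{GPP}, with initial density in $L^2(\mu)$, equals $\Phi(u_0,W)$ almost surely.
\end{enumerate}
\end{theorem}

\begin{theorem}[Stability, Theorem~\ref{thm:stability} below]\label{thm:main2}
Let $u$ be as in Theorem~\ref{thm:main}.i. Let $\tilde u$ be any energy solution with the same initial condition and noise, for a nonlinearity $\tilde B$ with $\|B-\tilde B\|\le1$. Then
\[
 \P\Big(\|u-\tilde u\|_{L^2(0,T;E)}>L\,\|B-\tilde B\|\Big)\le\frac{C}{\log L},\qquad L\ge2,
\]
where $C$ depends only on $A,B,\sigma,T$ and the constant in Definition~\ref{def:energy}. In particular, the Galerkin approximations converge to $u$ in probability at rate $\omega(K)$.
\end{theorem}

Both theorems are proved for polynomial nonlinearities of any degree, in the sense of Definition~\ref{def:subcritical}. The decay of $\omega$ cannot be dropped from the assumptions.

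\begin{theorem}[Failure at criticality, Example~\ref{ex:critical} below]\label{thm:main3}
There are $A$ satisfying Assumption~\ref{ass:A} and $B$ with $\|B\|<\infty$ such that~\eqref{eq:spde} is well posed in law in the sense of~\cite{GPP}, but has two different energy solutions with the same initial condition $u_0\sim\mu$ and the same noise.
\end{theorem}

\begin{remark}
We do not decide what happens in the logarithmic gap between Theorems~\ref{thm:main} and~\ref{thm:main3}, nor for particular critical equations such as the fractional Burgers equation of order $3/2$. Operators with continuous spectrum and initial laws singular to $\mu$ are not covered.
\end{remark}

\subsection*{Structure of the paper}

Section~\ref{sec:setup} introduces the function spaces, the class of drifts and the notion of solution. Section~\ref{sec:strong} contains the proofs of Theorems~\ref{thm:main} and~\ref{thm:main2}. We solve the backward equation in Section~\ref{sec:backward}, derive the stability estimate in Section~\ref{sec:stability}, construct $\Phi$ in Section~\ref{sec:construction}, and treat the solutions of~\cite{GPP} in Section~\ref{sec:GPP}. Section~\ref{sec:examples} gives the examples, the last of which proves Theorem~\ref{thm:main3}. Two computations are deferred to the appendix. Assumption~\ref{ass:A} is in force throughout.

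\section{Functional analytic setup}\label{sec:setup}

\subsection{Function spaces and operator bounds}

Let $\cC$ be the space of polynomials in finitely many coordinates $x_k$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\mu)$, and $D_k=\partial/\partial x_k$. The normalized Hermite polynomials $(h_\alpha)$ span $\cC$ and form an orthonormal basis. Define
\[
 \cN h_\alpha=\Big(\sum_k\alpha_k\Big)h_\alpha,\qquad \Lambda h_\alpha=\Big(\sum_k\alpha_k\lambda_k\Big)h_\alpha .
\]
Thus $\cN$ is the number operator, and $-\Lambda$ is the generator of~\eqref{eq:spde} with $B=0$. Let $\pi_m=\one_{\cN=m}$ be the projection onto the $m$-th chaos. Let $\cH^{\pm1}$ be the completion of $\cC$ under $\|F\|_{\pm1}=\|(1+\Lambda)^{\pm1/2}F\|$. Since $D_k$ lowers $\alpha_k$ by one and multiplies by $\sqrt{\alpha_k}$,
\begin{equation}\label{eq:identities}
 \E_\mu\|DF\|_V^2=\langle\Lambda F,F\rangle,\qquad
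 \E_\mu\|D^2F\|_{V\otimes H}^2=\langle\Lambda(\cN-1)F,F\rangle,\qquad
 \|D^j\pi_mF\|\le m^{j/2}\|F\|.
\end{equation}
Here $D^jF$ is measured in the Hilbert--Schmidt norm. Operators act coordinatewise on functions with values in a separable Hilbert space, and squared norms are summed over the coordinates.

For a linear map $\cG:\cC\to\cH^{-1}$ we put
\[
 \op{\cG}=\sup\big\{\|\cG F\|_{-1}:F\in\cC,\ \|e^{\cN}F\|_1\le1\big\},
\]
and we extend $\cG$ by continuity if this is finite. A vector field $b=(b_k)$ with $b_k\in\cC$ defines the operator $\cG_bF=\sum_kb_kD_kF$. We call $b$ a \emph{Galerkin field} if only finitely many $b_k$ are nonzero and
\[
 \operatorname{div}b(x)=x\cdot b(x)\le C(1+|x|^2),
\]
where $|x|$ is the Euclidean norm of the finitely many coordinates involved. The equality says that $b$ is divergence free with respect to $\mu$. The inequality prevents explosion.

\begin{definition}[Subcritical drift]\label{def:subcritical}
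A linear map $\cG:\cC\to\cH^{-1}$ is a \emph{subcritical drift} if the following hold.
\begin{enumerate}[(G1)]
\item Finite degree: $\op{\cG}<\infty$, and there is $\ell\in\mathbb N$ with $\pi_m\cG\pi_n=0$ for $|m-n|>\ell$.
\item Smallness at high frequencies:
$\displaystyle\lim_{K\to\infty}\sup_m\big\|\one_{\Lambda>Ke^m}\pi_m\cG\big\|_{L(\cH^1,\cH^{-1})}=0$.
\item Approximation: there are Galerkin fields $b^M$ with $\op{\cG_{b^M}-\cG}\to0$.
\end{enumerate}
\end{definition}

As in~\cite[Section~2]{GPP}, the drift associated with $B$ is defined by
\begin{equation}\label{eq:GB}
 \langle\cG_BF,F'\rangle=\E_\mu\langle B(D^2F'),DF\rangle-\E_\mu\langle B(D^2F),DF'\rangle,\qquad F,F'\in\cC.
\end{equation}

\begin{lemma}[Bounds for $\cG_B$]\label{lem:bilinear}
We have $\op{\cG_B}\le2\|B\|$. Under Assumption~\ref{ass:B}, $\cG_B$ is a subcritical drift.
\end{lemma}

\begin{proof}
The first term in~\eqref{eq:GB} raises the chaos of $F$ by one, and the second lowers it by one. Hence~\eqref{eq:identities} gives
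\begin{equation}\label{eq:GBbound}
 \|\cG_BF\|_{-1}\le2\|B\|\,\|\cN^{1/2}F\|_1,\qquad \|\pi_m\cG_BF\|_{-1}\le2\sqrt m\,\|B\|\,\|F\|_1 .
\end{equation}
This proves the first claim and (G1) with $\ell=1$.

For (G2) let $K\ge1$ and $R=Ke^m$, so that $m\le\log R$, and let $F'=\one_{\Lambda>R}\pi_mF'$. We split $B$ at the frequency $R'=\sqrt R$. We have
\[
 \E_\mu\|\Pi_{R'}DF'\|_V^2\le R'm\|F'\|^2,\qquad \E_\mu\|\Pi_{R'}^{\otimes2}D^2F'\|_{V\otimes H}^2\le R'm^2\|F'\|^2 ,
\]
and therefore $|\langle\cG_{B^{R'}}F,F'\rangle|\le2m\sqrt{R'}\|B\|\|F\|_1\|F'\|$. Moreover $\|F'\|\le R^{-1/2}\|F'\|_1$. Applying~\eqref{eq:GBbound} to $B-B^{R'}$, we obtain
\[
 \big\|\one_{\Lambda>R}\pi_m\cG_B\big\|_{L(\cH^1,\cH^{-1})}\le2\|B\|R^{-1/4}\log R+2\,\omega(\sqrt R)\sqrt{\log R}.
\]
The right hand side tends to zero as $R\to\infty$, and $R\ge K$.

For (G3) let $b_{ijk}=\langle B^K(e_i,e_j),e_k\rangle$ and $b_k(x)=\sum_{i,j}b_{ijk}(x_ix_j-\delta_{ij})$. Polarizing $\langle B(f,f),f\rangle=0$ gives $b_{ijk}+b_{jki}+b_{kij}=0$. It follows that $\operatorname{div}b=x\cdot b=-\sum_{i,k}b_{iik}x_k$, so $b$ is a Galerkin field. By Gaussian integration by parts,
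\[
 \langle\cG_bF,F'\rangle=\sum_{i,j,k}b_{ijk}\,\E_\mu\big[D_iD_jD_kF\,F'+2D_iD_kF\,D_jF'+D_kF\,D_iD_jF'\big].
\]
The cyclic identity removes the first term and turns the second into $-\E_\mu\langle B^K(D^2F),DF'\rangle$. Thus $\cG_b=\cG_{B^K}$, and $\op{\cG_b-\cG_B}\le2\omega(K)$.
\end{proof}

\subsection{Energy solutions}

We work on a filtered probability space satisfying the usual conditions, and $W$ is a Brownian motion in its filtration.

\begin{definition}[Energy solution]\label{def:energy}
Let $\op{\cG}<\infty$ and $\cL=-\Lambda+\cG$. An adapted process $u=(u^k_t)_{k\ge1,\,t\le T}$ with continuous coordinates is an \emph{energy solution} for $\cG$, with noise $W$ and constant $c$, if the following hold.
\begin{enumerate}[i.]
\item Density bound: $\operatorname{law}(u_t)\le c\mu$ for all $t\le T$.
\item Energy estimate: for every step function $h:[0,T]\to\cC$, the process $I(h)_t=\int_0^th_s(u_s)\dd s$ satisfies
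\[
 \E\Big[\sup_{t\le T}|I(h)_t|^2\Big]\le c\int_0^T\|h_s\|_{-1}^2\dd s .
\]
Consequently $I$ extends continuously to $L^2(0,T;\cH^{-1})$.
\item Equation: for every $F\in\cC$,
\[
 F(u_t)=F(u_0)+I(\cL F)_t+\sum_k\sqrt{2\lambda_k}\int_0^tD_kF(u_s)\dd W^k_s .
\]
\end{enumerate}
An energy solution of~\eqref{eq:spde} is an energy solution for $\cG_B$.
\end{definition}

By the density bound, $I(h)$ is the Lebesgue integral whenever $h\in L^2(0,T;L^2(\mu))$. For linear $F$, condition iii.\ is the weak form of the equation. The definition in~\cite{GPP} uses only linear $F$, together with an approximation property in $p$-variation, and it asks for weaker moment bounds. We return to it in Section~\ref{sec:GPP}.

\begin{lemma}[It\^o formula and maximal inequality]\label{lem:ito}
Let $u$ be an energy solution for $\cG$. If $e^{\cN}F\in L^2(0,t;\cH^1)$ and $\partial_sF\in L^2(0,t;\cH^{-1})$ for some $t\le T$, then almost surely
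\begin{equation}\label{eq:ito}
 F_t(u_t)=F_0(u_0)+I\big((\partial_s+\cL)F\big)_t+\sum_k\sqrt{2\lambda_k}\int_0^tD_kF_s(u_s)\dd W_s^k .
\end{equation}
Moreover, for $F\in\cC$, possibly with values in a Hilbert space,
\begin{equation}\label{eq:maximal}
 \E\Big[\sup_{t\le T}|F(u_t)|^2\Big]\le C(c,T)\,(1+\op{\cG})^2\,\|e^{\cN}F\|_1^2 .
\end{equation}
\end{lemma}

The proof is in the appendix. Taking $F=x_k$ in~\eqref{eq:maximal} and using $\sum_k\lambda_k^{1-\sigma}<\infty$, we see that $u$ has continuous paths in $E$. The next lemma is the It\^o trick of~\cite{GuJ}.

\begin{lemma}[Sufficient conditions for an energy solution]\label{lem:reversal}
Let $b_k\in\cC$ and $\op{\cG_b}<\infty$. Suppose that $u_t\sim\mu$ for all $t$, that
\begin{equation}\label{eq:sde}
 \dd u^k=(-\lambda_ku^k+b_k(u))\dd t+\sqrt{2\lambda_k}\,\dd W^k,\qquad k\ge1,
\end{equation}
and that $(u_{T-t})_t$ is a weak solution of~\eqref{eq:sde} with $-b$ in place of $b$. Then $u$ is an energy solution for $\cG_b$, with a constant that depends only on $T$.
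\end{lemma}

\begin{proof}
Only the energy estimate needs proof. Let $F_s=(1+\Lambda)^{-1}h_s$, so that $\|F_s\|_1=\|h_s\|_{-1}$. On each interval where $F$ is constant we add It\^o's formulas for $u$ and for its time reversal. The increments of $F(u)$ cancel, and so do the terms containing $b$. This leaves
\[
 2\int_0^t\Lambda F_s(u_s)\dd s=M_t+\hat M_T-\hat M_{T-t},
\]
where $M$ and $\hat M$ are martingales in the forward and backward filtration, and $\E M_T^2=\E\hat M_T^2=2\int_0^T\langle\Lambda F_s,F_s\rangle\dd s$. Doob's inequality bounds $I(\Lambda F)$, and the Cauchy--Schwarz inequality bounds $I(F)$.
\end{proof}

For a Galerkin field, \eqref{eq:sde} consists of a non-exploding finite-dimensional SDE and independent Ornstein--Uhlenbeck processes. It has a unique strong solution, the measure $\mu$ is invariant, and reversing time in the stationary solution replaces $b$ by $-b$. If $\operatorname{law}(u_0)\le c_0\mu$, the law of the solution is at most $c_0$ times the stationary law. So the solution is an energy solution whose constant depends only on $c_0$ and $T$.

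\section{Stability and strong solutions}\label{sec:strong}

In this section $\cG$ is a fixed subcritical drift, and implicit constants may depend on $A$, $\sigma$ and $\cG$. Condition (G3) is not used before Section~\ref{sec:construction}.

\subsection{Construction of the backward evolution}\label{sec:backward}

We fix the weight
\[
 z=e^{5+\sigma/2},\qquad \|F\|_{\cZ}=\|z^{\cN}F\|,
\]
and let $\cZ$ be the corresponding Hilbert space. For $K\ge1$ we define
\[
 R_m=Ke^m,\qquad P=\sum_m\one_{\Lambda\le R_m}\pi_m,\qquad \cG^\flat=P(1+\cG),\qquad\cG^\sharp=(1-P)(1+\cG),
\]
so that
\begin{equation}\label{eq:split}
 -\Lambda+\cG=-(1+\Lambda)+\cG^\sharp+\cG^\flat .
\end{equation}
A function in the range of $P\pi_m$ is a polynomial of degree $m$ in $\Pi_{R_m}x$. It is important that $z$ is chosen before $K$.

\begin{lemma}[Bounds for $\cG^\sharp$ and $\cG^\flat$]\label{lem:split}
There is $K\ge1$ such that for all $F$ and $m$
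\begin{equation}\label{eq:sharpflat}
 \|z^{\cN}\cG^\sharp F\|_{-1}\le\tfrac12\|z^{\cN}F\|_1,\qquad
 \|\pi_m\cG^\flat F\|\lesssim R_m^{1/2}(e/z)^m\|z^{\cN}F\|_1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $F_{[m]}=\sum_{|n-m|\le\ell}\pi_nF$. By (G1), $\pi_m(1+\cG)F=\pi_m(1+\cG)F_{[m]}$. Let $\varepsilon_K$ be the sum of $(1+K)^{-1}$ and the supremum in (G2). Then
\[
 \|z^{\cN}\cG^\sharp F\|_{-1}^2\le\varepsilon_K^2\sum_mz^{2m}\|F_{[m]}\|_1^2\le(2\ell+1)z^{2\ell}\varepsilon_K^2\|z^{\cN}F\|_1^2,
\]
and $\varepsilon_K\to0$. For the second bound we use that $\Lambda\le R_m$ on the range of $P\pi_m$:
\[
 \|\pi_m\cG^\flat F\|\le(1+R_m)^{1/2}(1+\op{\cG})\|e^{\cN}F_{[m]}\|_1\lesssim R_m^{1/2}(e/z)^m\|z^{\cN}F\|_1.\qedhere
\]
\end{proof}

We keep this $K$ from now on. Since $z>e^{3/2}$, the second bound in~\eqref{eq:sharpflat} is summable in $m$. So $\cG^\flat F$ is a function in $L^2(\mu)$, although $\cG F$ is only a distribution.

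\begin{proposition}\label{prop:backward}
For $F\in\cZ$ the equation
\begin{equation}\label{eq:backward}
 \partial_tF_t=-(1+\Lambda)F_t+\cG^\sharp F_t,\qquad F_0=F,
\end{equation}
has a solution that depends linearly on $F$, with $z^{\cN}\partial_tF\in L^2(\R_+;\cH^{-1})$ and
\begin{equation}\label{eq:backward-energy}
 \int_0^\infty\|z^{\cN}F_t\|_1^2\dd t\le\|F\|_{\cZ}^2 .
\end{equation}
Define functions with values in $L^2(\R_+;\ell^2)$ and in $L^2(\R_+)$ by
\[
 \cJ F=\big(\sqrt{6\lambda_k}\,D_kF_t\big)_{t\ge0,\,k\ge1},\qquad \cK F=\big(\cG^\flat F_t\big)_{t\ge0}.
\]
Then $P\cK=\cK$ and
\begin{equation}\label{eq:JK}
 \|\cJ F\|_{\cZ}\le\tfrac12\|F\|_{\cZ},\qquad\|\pi_m\cK F\|\lesssim R_m^{1/2}(e/z)^m\|F\|_{\cZ}.
\end{equation}
\end{proposition}

\begin{proof}
By~\eqref{eq:sharpflat}, the operator $1+\Lambda-z^{\cN}\cG^\sharp z^{-\cN}:\cH^1\to\cH^{-1}$ is bounded and coercive with constant $1/2$. The theorem of J.-L.~Lions on variational evolution equations gives a unique solution $z^{\cN}F_t$, and $\partial_t\|z^{\cN}F_t\|^2\le-\|z^{\cN}F_t\|_1^2$. This proves~\eqref{eq:backward-energy}. Since $z^{\cN}D_k=z^{-1}D_kz^{\cN}$, we get from~\eqref{eq:identities}
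\[
 \|\cJ F\|_{\cZ}^2=\frac6{z^2}\int_0^\infty\langle\Lambda z^{\cN}F_t,z^{\cN}F_t\rangle\dd t\le\frac6{z^2}\|F\|_{\cZ}^2 .
\]
The bound for $\cK$ follows from~\eqref{eq:sharpflat} and~\eqref{eq:backward-energy}.
\end{proof}

The operators $\cJ$ and $\cK$ act on Hilbert space valued functions with the same bounds, so they can be composed. Let $\iota(x)=x$, viewed as an $E$-valued function, and note that $\|\iota\|_{\cZ}^2=z^2\sum_k\lambda_k^{-\sigma}<\infty$. The central object of the proof is
\begin{equation}\label{eq:Psi}
 \Psi=(\cK\cJ^j\iota)_{j\ge0},
\end{equation}
which takes values in the Hilbert direct sum of the target spaces. It depends on $\cG$, but not on any solution. By~\eqref{eq:JK},
\begin{equation}\label{eq:Psi-bound}
 P\Psi=\Psi,\qquad\|\pi_m\Psi\|\lesssim R_m^{1/2}(e/z)^m .
\end{equation}

\begin{lemma}[Lipschitz bound for $\Psi$]\label{lem:lipschitz}
There is a measurable $\rho:E\to[0,\infty]$ such that $\Psi=\sum_m\pi_m\Psi$ converges on $\{\rho<\infty\}$ and satisfies there
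\begin{equation}\label{eq:lipschitz}
 |\Psi(x)-\Psi(y)|\le(\rho(x)+\rho(y))\,\|x-y\|_E .
\end{equation}
If $u$ is an energy solution with constant $c$ for any drift $\cG'$, then $t\mapsto\rho(u_t)$ is almost surely finite and continuous, and
\begin{equation}\label{eq:rho}
 \E\Big[\sup_{t\le T}\rho(u_t)^2\Big]\lesssim C(c,T)(1+\op{\cG'})^2 .
\end{equation}
\end{lemma}

\begin{proof}
The function $\Psi_m=\pi_m\Psi$ is a polynomial of degree $m$ in $\Pi_{R_m}x$. Put
\[
 g_m=\sum_{j=0}^m\frac{|D^j\Psi_m|}{j!},\qquad\rho=\sum_mR_m^{\sigma/2}g_m .
\]
Let $w=\|\Pi_{R_m}(x-y)\|_H$, so that $w\le R_m^{\sigma/2}\|x-y\|_E$. If $w\le1$, Taylor's formula gives $|\Psi_m(x)-\Psi_m(y)|\le g_m(x)w$. If $w>1$, the triangle inequality gives the bound $(g_m(x)+g_m(y))w$. Summing over $m$ proves~\eqref{eq:lipschitz}.

The Hermite expansion of $D^j\Psi_m$ contains only terms with $\cN\le m$ and $\Lambda\le R_m$. By~\eqref{eq:identities},
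\[
 \|e^{\cN}D^j\Psi_m\|_1\le e^m(1+R_m)^{1/2}m^{j/2}\|\Psi_m\| .
\]
We apply~\eqref{eq:maximal}, the inequality $\sum_jm^{j/2}/j!\le e^m$, and~\eqref{eq:Psi-bound}. Up to the constant from~\eqref{eq:maximal}, this gives
\[
 R_m^{\sigma/2}\,\E\Big[\sup_{t\le T}g_m(u_t)^2\Big]^{1/2}\lesssim R_m^{1+\sigma/2}e^{3m}z^{-m}=K^{1+\sigma/2}e^{-m},
\]
by the choice of $z$. This proves~\eqref{eq:rho}. It also shows that the series of continuous processes defining $\rho(u_t)$ converges uniformly, almost surely.
\end{proof}

\subsection{The stability estimate}\label{sec:stability}

\begin{theorem}[Stability and pathwise uniqueness]\label{thm:stability}
Let $u$ and $v$ be energy solutions with constant $c$ for drifts $\cG_u$ and $\cG_v$, with the same noise and with $u_0=v_0$. Suppose that
\[
 \delta=\op{\cG_u-\cG}+\op{\cG_v-\cG}\le2 .
\]
Then, with $C$ depending only on $A,\sigma,\cG,c,T$,
\[
 \P\big(\|u-v\|_{L^2(0,T;E)}>L\delta\big)\le\frac C{\log L},\qquad L\ge2 .
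\]
In particular, $u=v$ almost surely if $\cG_u=\cG_v=\cG$.
\end{theorem}

Together with Lemma~\ref{lem:bilinear}, this proves Theorem~\ref{thm:main2}.

\begin{proof}
Let $a>0$, let $\beta=6a^2$, and define the stopping time
\[
 \tau=T\wedge\inf\{t:\rho(u_t)+\rho(v_t)\ge a\}.
\]
By~\eqref{eq:rho}, $\P(\tau<T)\le Ca^{-2}$. For $F\in L^2(\mu)$, possibly with values in a Hilbert space, we write
\[
 \Delta_t(F)=F(u_t)-F(v_t),\qquad X(F)=\E\int_0^\tau e^{-\beta t}|\Delta_t(F)|^2\dd t .
\]
The quadratic form $X$ is additive over the coordinates of $F$, and the density bound gives
\begin{equation}\label{eq:X-bounded}
 X(F)\le4cT\|F\|^2 .
\end{equation}

\emph{Step 1.} We claim that for $F\in\cZ$
\begin{equation}\label{eq:key}
 X(F)\le X(\cJ F)+\frac3\beta X(\cK F)+\frac{3c}\beta\,\delta^2\|F\|_{\cZ}^2 .
\end{equation}
It suffices to consider real valued $F$. Let $(F_r)$ solve~\eqref{eq:backward}. We fix $t\le T$ and apply~\eqref{eq:ito} to $s\mapsto F_{t-s}$, once for $u$ and once for $v$. By~\eqref{eq:split},
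\[
 (\partial_s-\Lambda+\cG_u)F_{t-s}=\cG^\flat F_{t-s}+(\cG_u-\cG)F_{t-s},
\]
and likewise for $v$. The initial terms cancel, so
\begin{equation}\label{eq:mild}
 \Delta_t(F)=\sum_k\sqrt{2\lambda_k}\int_0^t\Delta_s(D_kF_{t-s})\dd W^k_s+\int_0^t\Delta_s(\cG^\flat F_{t-s})\dd s+\mathcal R_t,
\end{equation}
where $\mathcal R_t=I^u((\cG_u-\cG)F_{t-\cdot})_t-I^v((\cG_v-\cG)F_{t-\cdot})_t$. The energy estimate and~\eqref{eq:backward-energy} give
\[
 \E[\mathcal R_t^2]\le c\,\delta^2\int_0^\infty\|e^{\cN}F_r\|_1^2\dd r\le c\,\delta^2\|F\|_{\cZ}^2 .
\]
On the event $\{t\le\tau\}$ we may insert $\one_{s\le\tau}$ in both integrals in~\eqref{eq:mild}. Call the resulting integrals $M_t$ and $Y_t$. By It\^o's isometry and $e^{-\beta t}\le e^{-\beta s}$,
\[
 \int_0^Te^{-\beta t}\,\E[M_t^2]\dd t\le\int_0^\infty\sum_k2\lambda_kX(D_kF_r)\dd r=\frac13X(\cJ F).
\]
By the Cauchy--Schwarz inequality,
\[
 e^{-\beta t}Y_t^2\le\frac1\beta\int_0^{t\wedge\tau}e^{-\beta s}|\Delta_s(\cG^\flat F_{t-s})|^2\dd s,
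 \qquad\text{so}\qquad
 \int_0^Te^{-\beta t}\,\E[Y_t^2]\dd t\le\frac1\beta X(\cK F).
\]
Now~\eqref{eq:key} follows from $\one_{t\le\tau}|\Delta_t(F)|^2\le3(M_t^2+Y_t^2+\mathcal R_t^2)$.

\emph{Step 2.} We apply~\eqref{eq:key} to $\iota,\cJ\iota,\dots,\cJ^{n-1}\iota$ in turn and obtain
\[
 X(\iota)\le X(\cJ^n\iota)+\frac3\beta\sum_{j<n}X(\cK\cJ^j\iota)+\frac{3c}\beta\,\delta^2\sum_{j<n}4^{-j}\|\iota\|_{\cZ}^2 .
\]
The first term tends to zero by~\eqref{eq:JK} and~\eqref{eq:X-bounded}. Recalling~\eqref{eq:Psi}, we get
\[
 X(\iota)\le\frac3\beta X(\Psi)+\frac{C\delta^2}\beta .
\]

\emph{Step 3.} By~\eqref{eq:lipschitz} and the definition of $\tau$, we have $X(\Psi)\le a^2X(\iota)$. Since $\beta=6a^2$ and $X(\iota)$ is finite, it follows that $X(\iota)\le2C\delta^2/\beta$. Hence
\[
 \E\int_0^\tau\|u_t-v_t\|_E^2\dd t\le\frac{2Ce^{\beta T}}\beta\,\delta^2 .
\]
Choose $a$ so that $\beta T=\log L$. By Markov's inequality,
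\[
 \P\big(\|u-v\|_{L^2(0,T;E)}>L\delta\big)\le\P(\tau<T)+\frac{2CT}{L\log L}\le\frac{C'}{\log L}.
\]
This also holds for $\delta=0$, because then $u=v$ on $[0,\tau]$. In that case we let $L\to\infty$.
\end{proof}

\subsection{Construction of strong solutions}\label{sec:construction}

\begin{theorem}[Strong existence]\label{thm:existence}
There is a measurable map $\Phi$ such that, whenever $\operatorname{law}(u_0)\le c_0\mu$ for some $c_0$, the process $u=\Phi(u_0,W)$ is the unique energy solution for $\cG$ with initial condition $u_0$ and noise $W$. It is adapted to the completed filtration generated by $u_0$ and $W$. For any Galerkin fields $b^M$ as in (G3), the solutions $u^M$ of~\eqref{eq:sde} with the same data converge to $u$ in $L^2(\Omega;C([0,T];E))$.
\end{theorem}

\begin{proof}
The $u^M$ are energy solutions with a common constant $c$. By Theorem~\ref{thm:stability} they form a Cauchy sequence in probability in $L^2(0,T;E)$. For $h\in\cC$ the processes $h(u^M)$ therefore converge in measure on $[0,T]\times\Omega$. They are bounded in $L^4$, so they converge in $L^2$.

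Let $F\in\cC$ and $\cL^M=-\Lambda+\cG_{b^M}$. For every $h\in\cC$,
\begin{equation}\label{eq:approx-drift}
 \limsup_{M\to\infty}\E\Big[\sup_{t\le T}\Big|I^M(\cL^MF)_t-\int_0^th(u^M_s)\dd s\Big|^2\Big]\le cT\|\cL F-h\|_{-1}^2 .
\end{equation}
Since $\cC$ is dense in $\cH^{-1}$, the processes $I^M(\cL^MF)$ are Cauchy in $L^2(\Omega;C[0,T])$. So are the stochastic integrals in Definition~\ref{def:energy}.iii, and hence so are the $F(u^M)$. Taking $F=x_k$ gives an adapted limit $u$ with continuous coordinates. By~\eqref{eq:maximal} and $\sum_k\lambda_k^{1-\sigma}<\infty$, the convergence holds in $L^2(\Omega;C([0,T];E))$.

Conditions i.\ and ii.\ pass to the limit. Then~\eqref{eq:approx-drift} identifies the limit of $I^M(\cL^MF)$ as $I(\cL F)$, which gives iii. Uniqueness is part of Theorem~\ref{thm:stability}.

Finally, each $u^M$ is a non-anticipating measurable function of $(u_0,W)$. Choose a subsequence that converges almost surely when $u_0\sim\mu$, and let $\Phi$ be its limit. In general $u_0$ is independent of $W$ and has a density with respect to $\mu$, so the same subsequence converges almost surely to $\Phi(u_0,W)$.
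\end{proof}

The last paragraph shows that $\Phi(u_0,W)$ is defined for every initial law $\nu\ll\mu$. Together with Lemma~\ref{lem:bilinear}, the theorem proves Theorem~\ref{thm:main}.i.

\subsection{Pathwise uniqueness for square integrable initial densities}\label{sec:GPP}

Let $\cG=\cG_B$, and suppose that the assumptions of~\cite{GPP} hold in addition to ours. They involve a dense space $S\subset V$ of test functions. The cylinder functions of~\cite{GPP} are polynomials in finitely many $x(f)$ with $f\in S$, and the spaces $\cH_0^{\pm1}$ there are our $\cH^{\pm1}$, with equivalent norms. An energy solution in the sense of~\cite{GPP} satisfies, for cylinder functions $F$,
\begin{equation}\label{eq:GPP-bounds}
 |\E F(u_t)|\lesssim\|F\|,\qquad\E\Big[\sup_{t\le T}|I(F)_t|\Big]\lesssim\|F\|_{-1}.
\end{equation}
Moreover, for $f\in S$ the process
\begin{equation}\label{eq:GPP-martingale}
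 M^f_t=u_t(f)-u_0(f)-I\big(\cL\,x(f)\big)_t
\end{equation}
is a continuous martingale with quadratic variation $2t\|f\|_V^2$. By~\eqref{eq:GPP-bounds} and~\eqref{eq:GBbound}, this extends by continuity to $f\in V$. The noise of $u$ is $W^k=M^{e_k}/\sqrt{2\lambda_k}$, which is a sequence of independent Brownian motions by L\'evy's theorem.

We use three results from~\cite[Sections~3.1 and~3.3]{GPP}.
\begin{enumerate}[(a)]
\item On $\mathcal D=\{F\in\cH^1:\cL F\in L^2(\mu)\}$, the operator $\cL$ generates a strongly continuous contraction semigroup $(P_t)$ on $L^2(\mu)$.
\item For $F\in\mathcal D$ there are cylinder functions $F_n$ with $F_n\to F$ in $\cH^1$ and $\cL F_n\to\cL F$ in $\cH^{-1}$.
\item Every energy solution in their sense solves the martingale problem for $(\mathcal D,\cL)$. Every solution of this martingale problem whose densities are bounded in $L^2(\mu)$ is Markov with semigroup $(P_t)$.
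\end{enumerate}

\begin{theorem}\label{thm:GPP}
Let $u$ be an energy solution in the sense of~\cite{GPP}, with noise $W$ and with initial law $\nu$ such that $\dd\nu/\dd\mu\in L^2(\mu)$. Then $u=\Phi(u_0,W)$ almost surely.
\end{theorem}

\begin{proof}
Let $\bar u=\Phi(\bar u_0,\bar W)$, first with $\bar u_0\sim\mu$. Formula~\eqref{eq:ito} applies to the functions $F_n$ in (b), because they lie in $\cH^1$ and have finite chaos expansions. Passing to the limit, we see that $\bar u$ solves the martingale problem for $(\mathcal D,\cL)$. By (c) it is Markov with semigroup $(P_t)$.

Now weight the probability measure by $\frac{\dd\nu}{\dd\mu}(\bar u_0)$. Then $\bar u$ has the same law as $u$, again by (c), and it satisfies~\eqref{eq:GPP-bounds} by the Cauchy--Schwarz inequality. Choose $h_n\in\cC$ converging to $\cL x_k$ in $\cH^{-1}$. By~\eqref{eq:GPP-martingale},
\[
 \sqrt{2\lambda_k}\,W^k_t=\lim_{n\to\infty}\Big(u^k_t-u^k_0-\int_0^th_n(u_s)\dd s\Big)
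\]
in probability, and the same formula recovers $\bar W$ from $\bar u$. So $(u,W)$ and $(\bar u,\bar W)$ have the same law. The identity $\bar u=\Phi(\bar u_0,\bar W)$ therefore transfers to $(u,W)$.
\end{proof}

\section{Examples}\label{sec:examples}

In most examples Assumption~\ref{ass:B} follows from an estimate of the form
\begin{equation}\label{eq:power}
 |\langle B(\varphi),h\rangle|\lesssim\|(A^{(1-\kappa)/2}\otimes1)\varphi\|_{H\otimes H}\,\|A^{(1-\kappa)/2}h\|_H
\end{equation}
for some $\kappa\in(0,1)$ and all symmetric $\varphi$. Indeed,
\[
 \langle(B-B^K)(\varphi),h\rangle=\langle B(\varphi),h-\Pi_Kh\rangle+\langle B(\varphi-\Pi_K^{\otimes2}\varphi),\Pi_Kh\rangle,
\]
and $\lambda_i^{1-\kappa}\le K^{-\kappa}(\lambda_i+\lambda_j)$ whenever $\lambda_i\vee\lambda_j>K$. So~\eqref{eq:power} gives $\omega(K)\lesssim K^{-\kappa/2}$. In Examples~\ref{ex:domain}--\ref{ex:degree} the nonlinearity may be multiplied by any constant.

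\begin{example}[Conservative systems in a bounded open set]\label{ex:domain}
Let $O\subset\R^d$ be bounded and open, and let $H$ be a closed subspace of $L^2(O;\R^n)$. We extend functions by zero to $\R^d$. Let $A$ be any positive self-adjoint operator on $H$ such that
\[
 \|f\|_{H^\theta(\R^d)}\lesssim\|A^{1/2}f\|_H\qquad\text{for some }\theta>\theta_d=\max\Big\{\frac d2,\frac{d+2}4\Big\}.
\]
Let $\langle B(f,g),h\rangle=\int\Gamma(f,g):\nabla h$, where $\Gamma:\R^n\times\R^n\to\R^{n\times d}$ is symmetric and bilinear, and suppose that $\langle B(f,f),f\rangle=0$ on a dense subspace of $V$.

The min-max principle gives $\lambda_k\gtrsim k^{2\theta/d}$, so Assumption~\ref{ass:A} holds. Choose $\kappa>0$ with $a=(1-\kappa)\theta>\theta_d$. By interpolation, $\|f\|_{H^a}\lesssim\|A^{(1-\kappa)/2}f\|_H$. For symmetric $\varphi$, the first factor on the right of~\eqref{eq:power} therefore controls $\|\varphi\|_{H^a(\R^{2d})}$. Since $a>d/2$, restriction to the diagonal maps $H^a(\R^{2d})$ boundedly to $H^{a-d/2}(\R^d)$. This restriction can be paired with $\nabla h\in H^{a-1}$, because $(a-d/2)+(a-1)>0$. Thus~\eqref{eq:power} holds, and Theorems~\ref{thm:main} and~\ref{thm:main2} apply. We mention three cases.
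\begin{enumerate}[1.]
\item Burgers systems on $(0,1)$ with nonlinearity $\sum_{j,k}\Gamma^i_{jk}\partial_x(u^ju^k)$, where $\Gamma^i_{jk}$ is symmetric in its three indices. We may take $A=-\partial_x(\mathsf a\,\partial_x)$ with Dirichlet conditions, for any bounded, measurable, symmetric and uniformly elliptic matrix $\mathsf a(x)$. Here $\theta=1$ and $\theta_1=3/4$.
\item The same systems with the regional fractional Laplacian of order $\gamma\in(3/2,2)$, as in~\cite[Section~4]{GPP}. The form domain is $H_0^{\gamma/2}(0,1)$, on which extension by zero is bounded into $H^{\gamma/2}(\R)$. This is the full subcritical range.
\item Hyperviscous Navier--Stokes equations with white noise velocity in an arbitrary bounded open set. Here $H$ and $V$ are the closures of the divergence free fields in $C_c^\infty(O;\R^d)$ in $L^2$ and in $H^\theta(\R^d)$. The operator $A$ belongs to the form $\|(-\Delta)^{\theta/2}f\|_{L^2(\R^d)}^2$, and $\langle B(f,f),h\rangle=\int f\otimes f:\nabla h$. We obtain strong solutions for $\theta>1$ if $d=2$, which is again the full subcritical range, and for $\theta>3/2$ if $d=3$.
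\end{enumerate}
\end{example}

In the next two examples $H$ consists of the real mean zero functions on $\T^d$, the operator $A$ is a Fourier multiplier $\lambda(k)$, and $\widehat{B(f,g)}(k)=\sum_{p+q=k}c(p,q)\hat f(p)\hat g(q)$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:fourier}
 \|B\|^2\lesssim\sup_{k\neq0}\frac1{\lambda(k)}\sum_{p+q=k}\frac{|c(p,q)|^2}{\lambda(p)+\lambda(q)} .
\end{equation}

\begin{example}[Burgers equation within a logarithm of criticality]
Let $d=1$, $B(u,u)=\partial_xu^2$ and $\lambda(k)=|k|^{3/2}\log^r(e+|k|)$ with $r>0$. Let $M$ be the largest frequency with $\lambda(M)\le K$. A triple $p+q=k$ contributes to $B-B^K$ only if $|p|\vee|q|\ge J/2$, where $J=M\vee|k|$. By~\eqref{eq:fourier},
\[
 \omega(K)^2\lesssim\sup_k\frac{|k|^{1/2}}{\log^r(e+|k|)}\cdot\frac1{J^{1/2}\log^r(e+J)}\lesssim(\log K)^{-2r}.
\]
So there is a unique strong solution for every $r>1/2$. By power counting this equation is critical: the terms of its perturbative expansion gain only logarithms, and no positive amount of regularity.
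\end{example}

\begin{example}[Active scalars]
Let $d=2$, $\lambda(k)=|k|^\gamma$ and $B(u,u)=-\nabla^\perp(-\Delta)^{-(1+\alpha)/2}u\cdot\nabla u$ with $\alpha\in[0,1]$. The case $\alpha=1$ is the vorticity equation with the enstrophy measure, and $\alpha=0$ is the surface quasi-geostrophic equation. Up to a constant, $c(p,q)=(p^\perp\cdot q)(|p|^{-1-\alpha}-|q|^{-1-\alpha})$. Hence $|c(p,q)|\lesssim|k|(|p|\wedge|q|)^{-\alpha}$ always, and $|c(p,q)|\lesssim|k|^2|p|^{-1-\alpha}$ if $|p|\ge2|k|$. For $\gamma'>0$ this gives
\[
 |k|^{-\gamma'}\sum_{p+q=k}\frac{|c(p,q)|^2}{|p|^{\gamma'}+|q|^{\gamma'}}\lesssim|k|^{4-2\alpha-2\gamma'}\log(2+|k|).
\]
Applying~\eqref{eq:fourier} to $A^{1-\kappa}$, we obtain~\eqref{eq:power} in the full subcritical range $\gamma>2-\alpha$.
\end{example}

\begin{example}[Fluxes of higher degree]\label{ex:degree}
On mean zero functions on $\T$ consider
\[
 \partial_tu=-Au+\partial_x{:}u^p{:}+\sqrt{2A}\,\xi,\qquad A=(-\Delta)^{\gamma/2},\quad p\ge3,\quad\gamma>p-1 .
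\]
Let $b^K(u)=\Pi_K\partial_x{:}(\Pi_Ku)^p{:}$, and let $D_x$ be the derivative in the direction $\Pi_K\delta_x$. Gaussian integration by parts and the Leibniz rule give
\begin{equation}\label{eq:degree}
 \langle\cG_{b^K}F,F'\rangle=-\sum_{j=1}^p\binom pj\frac1{p+1-j}\,\E_\mu\int_\T D_x^jF'\;\partial_x\big(D_x^{p+1-j}F\big)\dd x .
\end{equation}
The term $j=0$ is absent because it is the integral of a derivative. Taking $F'=1$ shows that $b^K$ is divergence free with respect to $\mu$. Also $\langle u,b^K(u)\rangle=0$, so $b^K$ is a Galerkin field.

The function $x\mapsto D_x^jF$ is the restriction of $\Pi_K^{\otimes j}D^jF$ to the diagonal. Define $\cG$ by~\eqref{eq:degree} without the projections. Choose $\kappa>0$ with $a=(1-\kappa)\gamma/2>(p-1)/2$. For $j\le p$, restriction to the diagonal maps $H^a(\T^j)$ boundedly to $H^{a-(j-1)/2}(\T)$. The regularities of the two factors in~\eqref{eq:degree} add up to $2a-(p+1)/2>0$. Moreover $\E_\mu\|D^jF\|_{H^a(\T^j)}^2\lesssim m^j\langle\Lambda^{1-\kappa}F,F\rangle$ for $F$ in the $m$-th chaos. Hence $\cG$ changes the chaos by at most $p-1$, and
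\[
 |\langle\cG F,\pi_mF'\rangle|\lesssim(1+m)^{(p+1)/2}\|\Lambda^{(1-\kappa)/2}F\|\,\|\Lambda^{(1-\kappa)/2}F'\| .
\]
This gives (G1). It bounds the norm in (G2) by $C(1+m)^{(p+1)/2}(Ke^m)^{-\kappa/2}$, which gives (G2). Finally, $\|\varphi-\Pi_K^{\otimes j}\varphi\|_{H^a}\lesssim K^{-\kappa/2}\|\varphi\|_{H^{\gamma/2}}$ implies $\op{\cG-\cG_{b^K}}\lesssim K^{-\kappa/2}$. So Theorems~\ref{thm:stability} and~\ref{thm:existence} apply.
\end{example}

\begin{example}[A critical equation without pathwise uniqueness]\label{ex:critical}
Let $H=\ell^2(\mathbb N;\mathbb C)$, viewed as a real Hilbert space. Let $W^n$ be independent complex Brownian motions whose real and imaginary parts are independent and standard. Consider
\begin{equation}\label{eq:shell}
 \dd u^n=-\lambda_nu^n\dd t+i\,c_n(\Re u^{n+1})\,u^n\dd t+\sqrt{2\lambda_n}\,\dd W^n,\qquad c_n=\sqrt{6\lambda_n\lambda_{n+1}} .
\end{equation}
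We take $\lambda_1=1$ and choose $\lambda_{n+1}\ge2\lambda_n$ below, so Assumption~\ref{ass:A} holds. The nonlinearity rotates each mode, so $\langle B(f,f),f\rangle=0$, and it needs no Wick correction. The Cauchy--Schwarz inequality gives $\|B\|\le\sqrt6$. The approximation hypothesis of~\cite{GPP} holds with $S$ the finitely supported sequences and $\rho_N$ the projection onto $N$ modes, because for fixed test functions the errors in it vanish for large $N$. So energy solutions in the sense of~\cite{GPP} are unique in law. We construct two with the same data, by letting randomness enter from $n=\infty$ as in~\cite{Tsi}. For a failure of strong solvability at criticality in finite dimensions, see~\cite{LZ}.

\emph{Finite systems.} Let $u_0\sim\mu$ be independent of $W$. For a continuous real process $\vartheta$ with $\vartheta_0=0$, independent of $(u_0^n,W^n)$, put
\[
 Z^n[\vartheta]_t=e^{i\vartheta_t}Y^n_t,\qquad Y^n_t=e^{-\lambda_nt}\Big(u^n_0+\sqrt{2\lambda_n}\int_0^te^{\lambda_ns-i\vartheta_s}\dd W^n_s\Big).
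\]
Conditionally on $\vartheta$, the process $Y^n$ is a stationary Ornstein--Uhlenbeck process. The map $\vartheta\mapsto Z^n[\vartheta]$ is continuous for uniform convergence in probability.

The system of size $N$ is defined as follows. Let $(\vartheta,\vartheta')$ be a pair of Brownian motions, independent of $(u_0,W)$, with
\begin{equation}\label{eq:phases}
 [\vartheta]_t=[\vartheta']_t=4\lambda_Nt,\qquad[\vartheta,\vartheta']_t=2\lambda_Nt .
\end{equation}
Set $u^N=Z^N[\vartheta]$, and $u^n=Z^n[c_n\int_0^\cdot\Re u^{n+1}]$ for $n=N-1,\dots,1$. Define $v^N,\dots,v^1$ in the same way from $\vartheta'$. Then $u$ and $v$ both satisfy~\eqref{eq:shell} for $n<N$, with the same initial condition and noise. The processes $\vartheta,Y^N,\dots,Y^1$ are independent, and each $Y^n$ is reversible and rotation invariant. Therefore $(u^1_t,\dots,u^N_t)$ is standard Gaussian for every $t$, and the time reversal of $u$ has the law of the same construction with $-c_n$ in place of $c_n$. The same holds for $v$.

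\emph{Passage to the limit.} Suppose that $\lambda_1,\dots,\lambda_N$ have been chosen. In the system of size $N+1$, mode $N$ is rotated by the phases
\[
 \Big(c_N\int_0^\cdot\Re u^{N+1},\ c_N\int_0^\cdot\Re v^{N+1}\Big),
\]
which are independent of $(u_0^n,W^n)_{n\le N}$. By Lemma~\ref{lem:clt}, as $\lambda_{N+1}\to\infty$ they converge in law to the pair~\eqref{eq:phases}. By Skorokhod's representation and the continuity of the maps $Z^n$, the law of $(u^n,v^n,W^n)_{n\le N}$ in the system of size $N+1$ then converges to its law in the system of size $N$. We choose $\lambda_{N+1}\ge2\lambda_N$ so that these laws are within $\varepsilon2^{-N}$ in the Prokhorov distance for the supremum norm.

For each fixed set of modes the laws now converge as $N\to\infty$. The limits are consistent and define $(u,v,W)$. The equations and the time marginals pass to the limit. So does the Brownian property of $W$ in the joint filtration, and that of the noises of the reversed equations, which are continuous functionals of finitely many modes. By Lemma~\ref{lem:reversal}, $u$ and $v$ are energy solutions with the same initial condition and noise. Since every coordinate of the drift lies in $\cC$, they are also energy solutions in the sense of~\cite{GPP}.

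In the system of size $1$, the second identity in~\eqref{eq:products} gives $\E|u^1_T-v^1_T|^2=2-2e^{-4T}>0$. The limiting law of $(u^1,v^1)$ is within $\varepsilon$ of its law in that system. For small $\varepsilon$ we conclude that $\P(u\ne v)>0$, which proves Theorem~\ref{thm:main3}. Since $(u,W)$ and $(v,W)$ have the same law, neither solution is a function of $(u_0,W)$.
\end{example}

\appendix
\section{Auxiliary computations}

\begin{proof}[Proof of Lemma~\ref{lem:ito}]
For $a\in H^1(0,t)$ and $g\in\cH^{-1}$ we have
\[
 a(t)I(g)_t-\int_0^ta'(s)I(g)_s\dd s=I(ag)_t .
\]
This is integration by parts if $g\in\cC$, and it extends to $\cH^{-1}$ by the energy estimate. Together with Definition~\ref{def:energy}.iii and integration by parts for the stochastic integral, it gives~\eqref{eq:ito} for $F_s=a(s)h_\alpha$, and hence for finite sums of such functions.

For general $F$, let $F^n_s$ be the projection of $F_s$ onto the first $n$ Hermite polynomials in some enumeration. These projections commute with $\cN$ and $\Lambda$. Therefore $e^{\cN}F^n\to e^{\cN}F$ in $L^2(0,t;\cH^1)$ and $(\partial_s+\cL)F^n\to(\partial_s+\cL)F$ in $L^2(0,t;\cH^{-1})$. The hypotheses imply $F\in C([0,t];L^2(\mu))$, and $F^n_s\to F_s$ in $L^2(\mu)$ for every $s$. By the density bound, the energy estimate and~\eqref{eq:identities}, each term of~\eqref{eq:ito} converges in $L^2(\P)$.

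For~\eqref{eq:maximal} we apply the energy estimate and Doob's inequality in Definition~\ref{def:energy}.iii:
\[
 \E\Big[\sup_{t\le T}|F(u_t)|^2\Big]\le3c\big(\|F\|^2+T\|\cL F\|_{-1}^2+8T\|F\|_1^2\big).
\]
It remains to use $\|\cL F\|_{-1}\le(1+\op{\cG})\|e^{\cN}F\|_1$, and to sum over coordinates if $F$ is vector valued.
\end{proof}

\begin{lemma}\label{lem:clt}
In the system of size $N+1$ of Example~\ref{ex:critical}, the pair $(c_N\int_0^\cdot\Re u^{N+1},\,c_N\int_0^\cdot\Re v^{N+1})$ converges in law in $C([0,T];\R^2)$, as $\lambda_{N+1}\to\infty$, to the Brownian pair~\eqref{eq:phases}.
\end{lemma}

\begin{proof}
Write $\lambda=\lambda_{N+1}$, $\zeta_t=u^{N+1}_{t/\lambda}$ and $\zeta'_t=v^{N+1}_{t/\lambda}$. After rescaling the noises, It\^o's formula gives
\[
 \dd\zeta=-3\zeta\dd t+i\zeta\dd\vartheta+\sqrt2\,\dd W,\qquad\dd\zeta'=-3\zeta'\dd t+i\zeta'\dd\vartheta'+\sqrt2\,\dd W,
\]
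with $[\vartheta]_t=[\vartheta']_t=4t$ and $[\vartheta,\vartheta']_t=2t$. These equations do not depend on $\lambda$. Up to martingale terms,
\begin{equation}\label{eq:products}
\begin{aligned}
 \dd|\zeta|^2&=(4-2|\zeta|^2)\dd t,&\qquad\dd(\zeta\overline{\zeta'})&=(4-4\zeta\overline{\zeta'})\dd t,\\
 \dd(\zeta^2)&=-10\zeta^2\dd t,&\dd(\zeta\zeta')&=-8\zeta\zeta'\dd t .
\end{aligned}
\end{equation}
The martingales have second moments of order $t$, because $\zeta_t$ and $\zeta'_t$ are standard Gaussian. Hence the time averages of $|\zeta|^2$, $\zeta\overline{\zeta'}$, $\zeta^2$, $\zeta\zeta'$ converge in $L^2$ to $2,1,0,0$. Since $\Im\zeta\,\Im\zeta'=\frac12\Re(\zeta\overline{\zeta'}-\zeta\zeta')$, the time averages of $(\Im\zeta)^2$ and $\Im\zeta\,\Im\zeta'$ converge to $1$ and $1/2$. Now
\[
 3\int_0^t\Re\zeta_s\dd s=\Re(\zeta_0-\zeta_t)+m_t,\qquad m_t=-\int_0^t\Im\zeta_s\dd\vartheta_s+\sqrt2\,\Re W_t,
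\]
and likewise for $\zeta'$. Thus $[m]_t/t$ and $[m']_t/t$ tend to $4+2=6$, while $[m,m']_t/t$ tends to $1+2=3$. We have
\[
 c_N\int_0^t\Re u^{N+1}_s\dd s=\sqrt{\frac{6\lambda_N}{9\lambda}}\,\big(\Re(\zeta_0-\zeta_{\lambda t})+m_{\lambda t}\big).
\]
The first term vanishes uniformly in probability, because $|\zeta|$ is the modulus of a stationary Ornstein--Uhlenbeck process. By the functional central limit theorem for continuous martingales, the limit is a Brownian pair with variances $\frac23\lambda_N\cdot6t=4\lambda_Nt$ and covariance $\frac23\lambda_N\cdot3t=2\lambda_Nt$.
\end{proof}

\end{document}
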